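\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{defintro}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathit{BB}}
\newcommand{\SB}{\mathit{SB}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gate}{\mathfrak g}
\newcommand{\ext}[1]{{#1}^{\mathrm e}}

\begin{document}

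\title{Quasi-isometric classification of generic Bestvina--Brady groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under an explicit condition on the defining graphs, which almost all graphs satisfy, we prove that every quasi-isometry between two Bestvina--Brady groups extends to the ambient right-angled Artin groups. Two such groups are therefore quasi-isometric only if their graphs are isomorphic. The result holds for the kernel of any integral character that kills no generator, and the quasi-isometry type remembers the character as well. We also prove a quasi-isometric rigidity theorem for the Stallings--Bieri groups, and show that a finitely presented Bestvina--Brady group has a simply connected asymptotic cone if and only if its Dehn function is at most quadratic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph, with flag complex $\Delta(\Gamma)$ and right-angled Artin group $A_\Gamma$. The \emph{Bestvina--Brady group} $\BB_\Gamma$ is the kernel of the character $A_\Gamma\to\Z$ that takes the value $1$ on each vertex. It is finitely generated when $\Gamma$ is connected, and its higher finiteness properties mirror the connectivity of $\Delta(\Gamma)$ \cite{BB}. The oldest members of the family are the Stallings--Bieri groups $\SB_n$, for which $A_\Gamma$ is a product of $n$ free groups of rank two.

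The large-scale geometry of these groups has so far been studied through individual invariants. Chang, Garc\'ia-Mej\'ia and Migliorini \cite{CGMM} computed their Dehn functions, which sort the finitely presented ones into four classes. Hagen and Sisto \cite{HS} used coarse embeddings of products of trees to tell apart certain pairs with the same Dehn function, finiteness properties and asymptotic dimension. These results are steps towards the following problem.

\begin{question}\label{q:main}
When are two Bestvina--Brady groups quasi-isometric, and what do the quasi-isometries look like?
\end{question}

For the ambient groups there is a good answer in the generic case. Extending work of Bestvina, Kleiner and Sageev \cite{BKS}, Huang \cite{Huang} proved that quasi-isometric right-angled Artin groups with finite outer automorphism groups are isomorphic. These proofs start from top-dimensional quasiflats in a $\mathrm{CAT}(0)$ cube complex. That starting point is missing for $\BB_\Gamma$, which usually has no cocompact contractible model and can be quadratically distorted in $A_\Gamma$ \cite{Tran}.

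Here we answer Question~\ref{q:main} for almost all graphs. We show that the metric space $\BB_\Gamma$ determines the ambient group together with its height function.

\subsection{Main result}

We identify a set of vertices $\Lambda$ with the subgraph that it induces, and write $\Lambda^\perp$ for the set of vertices adjacent to every vertex of $\Lambda$. The \emph{link} of an edge $e$ is $\Lk(e)=e^\perp$. A graph is \emph{irreducible} if it is not a join of two nonempty subgraphs.

\begin{defintro}[Stiff graph]
A finite connected graph $\Gamma$ with at least one edge is \emph{stiff} if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $H_1(\Delta(\Gamma);\Z/2)=0$;
\item\label{S2} no star of a vertex separates $\Gamma$;
\item\label{S3} for every edge $e$, the graph $\Lk(e)$ is irreducible, has at least two vertices, and satisfies $\Lk(e)^\perp=e$.
\end{enumerate}
\end{defintro}

Condition \ref{S1} is automatic if $\BB_\Gamma$ is finitely presented. The proportion of graphs on $n$ labelled vertices that are stiff tends to $1$; see Section~\ref{sec:examples}.

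We allow more general height functions. Call an epimorphism $\chi\colon A_\Gamma\to\Z$ \emph{full} if it is nonzero on every vertex, and write $\BB_\Gamma^\chi$ for its kernel.

\begin{thmintro}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be stiff graphs, with full characters $\chi$ and $\chi'$. For every $K$ there is $C$ with the following property. If $f\colon\BB_\Gamma^\chi\to\BB_{\Gamma'}^{\chi'}$ is a $K$-quasi-isometry, then there are a $C$-bi-Lipschitz bijection $\Phi\colon A_\Gamma\to A_{\Gamma'}$ and a sign $\epsilon=\pm1$ such that
\[
d(\Phi(x),f(x))\le C\quad\text{for all }x\in\BB_\Gamma^\chi,
\qquad\text{and}\qquad
|\chi'\circ\Phi-\epsilon\chi|\le C\quad\text{on }A_\Gamma.
\]
Moreover, there is then a graph isomorphism $\Gamma\to\Gamma'$, $v\mapsto v'$, with $|\chi'(v')|=|\chi(v)|$ for all $v$.
\end{thmintro}

Inverting a generator is an automorphism of $A_\Gamma$, so we obtain the classification.

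\begin{corintro}\label{cor:class}
Let $\Gamma$ and $\Gamma'$ be stiff. Then $\BB_\Gamma$ and $\BB_{\Gamma'}$ are quasi-isometric if and only if $\Gamma\cong\Gamma'$. More generally, for full characters $\chi$ and $\chi'$, the following are equivalent:
\begin{enumerate}
\item $\BB_\Gamma^\chi$ and $\BB_{\Gamma'}^{\chi'}$ are quasi-isometric;
\item $\BB_\Gamma^\chi$ and $\BB_{\Gamma'}^{\chi'}$ are isomorphic;
\item the vertex-weighted graphs $(\Gamma,|\chi|)$ and $(\Gamma',|\chi'|)$ are isomorphic.
\end{enumerate}
\end{corintro}

In particular, the full characters of a single stiff graph give infinitely many quasi-isometry classes of kernels, although all these kernels have the same finiteness properties \cite{MMV}.

\subsection{Applications and further results}

Theorem~\ref{thm:main} also determines the quasi-isometry group. Combined with work of Huang and Kleiner \cite{HK}, it constrains every group in the quasi-isometry class.

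\begin{corintro}\label{cor:qi}
Let $\Gamma$ be stiff and $\chi$ full. Restriction gives an isomorphism
\[
\{[\Phi]\in\QI(A_\Gamma):\chi\circ\Phi-\chi\text{ or }\chi\circ\Phi+\chi\text{ is bounded}\}\longrightarrow\QI(\BB_\Gamma^\chi).
\]
\end{corintro}

\begin{corintro}\label{cor:groups}
Let $\Gamma$ be stiff and $\chi$ full. Every finitely generated group quasi-isometric to $\BB_\Gamma^\chi$ acts properly on a $\mathrm{CAT}(0)$ cube complex $Y$, in such a way that some quasi-isometry $A_\Gamma\to Y$ takes $\BB_\Gamma^\chi$ to within finite Hausdorff distance of an orbit.
\end{corintro}

The graphs defining the Stallings--Bieri groups are joins, and are not stiff. A separate argument shows that quasi-isometries still extend, although they may now rescale the height. Let $T$ be the Cayley tree of the free group $F_2$, and let $h\colon F_2\to\Z$ send both generators to $1$. Thus $\SB_n=\{x\in F_2^n:\sum_i h(x_i)=0\}$.

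\begin{thmintro}\label{thm:SB}
Let $n\ge3$.
\begin{enumerate}
\item Up to permuting the factors, every $K$-quasi-isometry of $\SB_n$ is within distance $C=C(K,n)$ of a product $f_1\times\dots\times f_n$ of $C$-quasi-isometries of $T$. There are real numbers $\lambda\ne0$ and $c_1,\dots,c_n$ with $|h\circ f_i-\lambda h-c_i|\le C$ for all $i$.
\item Let $G$ be a finitely generated group quasi-isometric to $\SB_n$. There are bounded valence trees $T_1,\dots,T_n$ quasi-isometric to $T$, closed subgroups $G_i\le\Aut(T_i)$ acting cocompactly, and a continuous epimorphism $\tau\colon G_1\times\dots\times G_n\to\Z$, nonzero on each factor, such that a finite index subgroup of $G$ maps with finite kernel onto a uniform lattice in $\ker\tau$.
\end{enumerate}
\end{thmintro}

Finally, it is asked in \cite[Section~1.2]{CGMM} whether a Bestvina--Brady group with cubic or quartic Dehn function can have simply connected asymptotic cones. Our tools show that it cannot.

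\begin{thmintro}\label{thm:cones}
If $\BB_\Gamma$ is finitely presented, then the following are equivalent: some asymptotic cone of $\BB_\Gamma$ is simply connected; all of them are; the Dehn function of $\BB_\Gamma$ is at most quadratic.
\end{thmintro}

Corollary~\ref{cor:class} needs some hypothesis, since $\BB_\Gamma$ is free whenever $\Gamma$ is a tree. We do not know whether stiffness of just one of the two graphs suffices, nor whether \ref{S2} and \ref{S3} can be weakened to finiteness of $\Out(A_\Gamma)$.

\subsection{Examples}\label{sec:examples}

\emph{Random graphs.} Let $\Gamma$ be the Erd\H os--R\'enyi graph $G(n,p)$, where $p\in(0,1)$ is constant or $p=n^{-\beta}$ with $0<\beta<1/3$. Except with probability at most $n^4(1-p^2(1-p)^2)^{n-4}$, which tends to $0$, any four distinct vertices $a,b,c,c'$ admit a fifth that is adjacent to $a$ and $b$ and to neither $c$ nor $c'$. This implies \ref{S2} and \ref{S3}. Also, $\Delta(\Gamma)$ is simply connected with probability tending to $1$ \cite{Kahle09}. So $\Gamma$ is stiff with probability tending to $1$. If $k\ge3$ and $1/(k+1)<\beta<1/k$, the resulting groups are typically of type $FP_k(\mathbb Q)$ but not $FP_{k+1}(\mathbb Q)$, by \cite{Kahle14} and \cite{BB}.

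\emph{Manifolds.} Suppose that $\Gamma$ has no induced square, and that $\Delta(\Gamma)$ is a closed connected manifold of dimension at least two satisfying \ref{S1}. Stars span contractible subcomplexes, so \ref{S2} follows from duality. The link of an edge $e$ has the homology of a sphere, so it is nonempty and not a cone. Since there are no squares, $\Lk(e)$ is irreducible and $\Lk(e)^\perp$ is a clique. This clique contains $e$ and is disjoint from $\Lk(e)$, so it equals $e$. Hence $\Gamma$ is stiff. For instance, the square-free flag triangulations of $S^2$, such as the icosahedron, define pairwise non-quasi-isometric groups. All of them are of type $F_2$ but not $F_3$, and have quadratic Dehn function by \cite{CGMM}.

\subsection{Strategy of the proof}

For an edge $e=\{a,b\}$, each coset of $\langle a,b\rangle\cong\Z^2$ meets a neighbourhood of the kernel in a quasi-line, which we call a \emph{strip}. The heart of the proof is to recognise strips from the metric alone.

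Moving a strip along a suitable geodesic of $A_{\Lk(e)}$ sweeps out a plane. By \ref{S3}, the position along this geodesic extends to a Lipschitz function on the whole asymptotic cone that is locally constant away from the plane. This property is preserved by quasi-isometries. Conversely, we show that a plane with such a function has a dense set of level lines that are limits of strips. To do so, we connect points of the plane by boundedly many paths, each with many parallel copies, and examine where the function can change. The bound comes from a count of \emph{bottlenecks}. No assumption on dimension or on higher finiteness properties is involved.

Once strips are preserved, we get a bijection between the edge sets of the two extension graphs. Whitney's theorem turns it into a graph isomorphism, and a theorem of Huang turns that into the map $\Phi$.

The overall scheme, from flats to a combinatorial model and back, is that of \cite{BKS,Huang}. Separation arguments in asymptotic cones go back to work such as \cite{KKL}. Our chains of hyperplanes are a relative form of the strongly separated hyperplanes of Behrstock and Charney \cite{BC}. Pushing paths into the kernel along a commuting generator is an idea from \cite{Dison,ABDDY,CGMM}. Matroids, which underlie Whitney's theorem, were applied to the isomorphism problem for Bestvina--Brady groups by Chang and Ruffoni \cite{CR}.

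\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:bottle} constructs the functions and the bottlenecks, and Section~\ref{sec:strips} uses them to recognise strips. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:extend}. Theorems~\ref{thm:SB} and~\ref{thm:cones} are proved in Sections~\ref{sec:SB} and~\ref{sec:cones}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a finite connected graph with at least one edge, $V$ is its vertex set, $A=A_\Gamma$, and $\chi$ is a full character. After inverting generators, we assume that $\chi(v)>0$ for all $v\in V$, and we put $D=\max_v\chi(v)$. A $K$-quasi-isometry has multiplicative, additive and coarse surjectivity constants at most $K$. The letter $C$ denotes a constant that may change from line to line. It depends only on the graphs and characters, and on $K$ when a $K$-quasi-isometry is present. Objects attached to $\Gamma'$ carry a prime.

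\subsection{Graphs}

We write $\Lk(v)=\{v\}^\perp$ and $\St(v)=\Lk(v)\cup\{v\}$. A graph is irreducible exactly when its complement graph is connected.

\begin{lemma}\label{lem:graph}
Let $\Gamma$ be stiff. Then every vertex has degree at least two, there are no vertices $v\ne w$ with $\Lk(w)\subseteq\St(v)$, the group $\Out(A)$ is finite, and $\Gamma$ is $3$-connected.
\end{lemma}

\begin{proof}
Every edge lies in at least two triangles. This gives the first claim and shows that $|V|\ge4$. Suppose that $\Lk(w)\subseteq\St(v)$ with $v\ne w$, and take an edge $e$ containing $w$ but not $v$. Then $\Lk(e)\subseteq\St(v)$. So either $\Lk(e)$ is a cone with apex $v$, or $v\in\Lk(e)^\perp$. Both contradict \ref{S3}. Together with \ref{S2}, this is the Laurence--Servatius criterion for $\Out(A)$ to be finite \cite{Laurence,Servatius}.

Suppose that a clique containing a vertex $v$ separates $\Gamma$. By \ref{S2}, some complementary component lies in $\St(v)$. Any vertex $w$ of that component has $\Lk(w)\subseteq\St(v)$, which is impossible. Finally, suppose that two non-adjacent vertices $a,c$ separate $\Gamma$, and let $U$ be a complementary component. As there is no cut vertex, some cycle contains exactly one edge from $a$ to $U$. But every triangle contains zero or two such edges, contradicting \ref{S1}.
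\end{proof}

\subsection{Hyperplanes}

Let $X$ be the universal cover of the Salvetti complex. Its vertex set is $A$, and $d$ denotes the word metric. We use the following standard facts.

Each hyperplane is labelled by a vertex of $\Gamma$, and crossing hyperplanes have adjacent labels. An edge path is geodesic if and only if it crosses no hyperplane twice. Two geodesic words for the same element differ by swapping adjacent commuting letters. The carrier of a hyperplane $H$ with label $a$ is convex, its vertices lie in one coset of $A_{\St(a)}$, and any other hyperplane crossing it crosses $H$. If $\gate$ is the nearest point projection, or \emph{gate map}, to the carrier, then $\gate(y)$ lies on a geodesic from $y$ to any given vertex of the carrier. A hyperplane separating $\gate(y)$ from $\gate(y')$ also separates $y$ from $y'$.

\subsection{The extension graph}

The \emph{extension graph} $\ext\Gamma$ of Kim and Koberda \cite{KK} has as vertices the conjugates $gvg^{-1}$, for $g\in A$ and $v\in V$. Two distinct vertices are adjacent when they commute. For $\Lambda\subseteq\Gamma$, we write $g\Lambda$ for the copy of $\Lambda$ in $\ext\Gamma$ obtained by conjugating by $g$. The graph $\ext\Gamma$ is connected, and each of its cliques lies in some $g\Gamma$. The centraliser of $v$ is $A_{\St(v)}$, so
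\begin{equation}\label{eq:copies}
gvg^{-1}\in k\Gamma\iff k\in gA_{\St(v)}.
\end{equation}
In particular, $g\Gamma$ and $gw\Gamma$ share the star $g\St(w)$.

\begin{theorem}[Huang {\cite[Section~4]{Huang}}]\label{thm:huang}
Let $A_\Gamma$ and $A_{\Gamma'}$ be non-cyclic, with finite outer automorphism groups. For every isomorphism $\alpha\colon\ext\Gamma\to\ext{\Gamma'}$ there is a unique bijection $\Phi\colon A_\Gamma\to A_{\Gamma'}$ with $\alpha(g\Gamma)=\Phi(g)\Gamma'$ for all $g$. Every quasi-isometry $A_\Gamma\to A_{\Gamma'}$ is at bounded distance from a bijection of this form.
\end{theorem}

In \cite{Huang} this is phrased in terms of the maximal standard flats through $g$, which correspond to the maximal cliques of $g\Gamma$.

\begin{lemma}\label{lem:cycles}
If $\Gamma$ satisfies \ref{S1}, then every cycle of $\ext\Gamma$ is a sum of triangles modulo $2$.
\end{lemma}

\begin{proof}
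It suffices to show that a $\Z/2$-valued $1$-cochain that vanishes on triangles is a coboundary. By \ref{S1}, it has a primitive on each $g\Gamma$, unique up to a constant. A primitive on $g\Gamma$ determines one on $gw\Gamma$, by requiring agreement on the connected graph $g\St(w)$. Transporting a primitive around a square $g,gv,gvw,gw$ of $X$ preserves its value at $gvg^{-1}$, and so returns the same primitive. As $X$ is simply connected, we can choose compatible primitives on all the copies. By \eqref{eq:copies}, they agree wherever two of them are defined.
\end{proof}

\subsection{Pushdowns and strips}

Let $N$ be the subgraph of the Cayley graph of $A$ induced by $\{x:|\chi(x)|\le2D\}$, with its path metric $d_N\ge d$. For $g\in A$ and $v\in V$, the \emph{pushdown} $\pi_v(g)$ is the unique element of $g\langle v\rangle$ whose height lies in $[0,\chi(v))$. Note that $d(g,\pi_v(g))\le|\chi(g)|$. A \emph{strip} is a set $N\cap gA_e$, where $e$ is an edge of $\Gamma$. Its \emph{class} is the edge $ge$ of $\ext\Gamma$.

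\begin{lemma}\label{lem:push}
\leavevmode
\begin{enumerate}
\item If $g,g'$ lie in one coset of $A_{\St(v)}$, then $d_N(\pi_v(g),\pi_v(g'))\le Cd(g,g')$. If moreover $g,g'\in N$, then $d_N(g,g')\le Cd(g,g')$.
\item For all $g\in A$ and $v,w\in V$, we have $d_N(\pi_v(g),\pi_w(g))\le C|\chi(g)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s\in\St(v)$, then $\pi_v(gs)=\pi_v(g)sv^k$ with $|k|\le2D$, and the path spelling $sv^k$ from $\pi_v(g)$ stays in $N$. Apply this along a geodesic from $g$ to $g'$. For $g\in N$ we also have $d_N(g,\pi_v(g))\le2D$, and (1) follows. If $v$ and $w$ are adjacent, then $\pi_v(g)$ and $\pi_w(g)$ lie in one strip, and (2) follows from (1). In general, follow a path from $v$ to $w$ in $\Gamma$.
\end{proof}

Since $\pi_v(gv)=\pi_v(g)$, part (2) shows that $N$ is connected. The kernel $\BB_\Gamma^\chi$ acts freely and cocompactly on $N$, so we use $(N,d_N)$ as its model. A strip $N\cap gA_{\{a,b\}}$ is coarsely parametrised by $t\mapsto\pi_b(ga^t)$, which is a quasi-isometric embedding $\Z\to N$ with uniform constants. Two strips of the same class lie in parallel flats, so they are at finite Hausdorff distance in $N$.

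The class of a strip can be read from displacements along it. Consider the vector space with basis the vertices of $\ext\Gamma$, with the $\ell^1$-norm, and write $[\mathbf v]$ for the basis vector of $\mathbf v$. Define a map $\theta$ from $A$ to this space by
\[
\theta(1)=0,\qquad\theta(gv)=\theta(g)+\chi(v)\,[gvg^{-1}].
\]
The rule is consistent around the squares of $X$, so $\theta$ is well defined, and it is $D$-Lipschitz. If $x,y$ lie in a strip of class $\{\mathbf a,\mathbf b\}$, then
\begin{equation}\label{eq:theta}
\theta(y)-\theta(x)=t([\mathbf a]-[\mathbf b])+O(1),\qquad\text{where } |t|+1\asymp d_N(x,y)+1.
\end{equation}
Here and below, $\asymp$ denotes equality up to a uniform multiplicative constant.

\subsection{Asymptotic cones}

Fix a non-principal ultrafilter. Limits, the phrase ``almost all $n$'', and the notation $O(r_n)$ refer to it. Given points $o_n\in N$ and scales $r_n\to\infty$, the \emph{asymptotic cone} $M$ consists of the classes $\lim x_n$ of sequences with $d_N(o_n,x_n)=O(r_n)$, with the metric $\lim d_N/r_n$. Uniform quasi-isometric embeddings induce bi-Lipschitz embeddings of cones, and uniform quasi-isometries induce bi-Lipschitz homeomorphisms. A \emph{limit strip} is a nonempty limit of a sequence of strips. It is a bi-Lipschitz copy of $\R$ in $M$.

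\section{Counting functions and bottlenecks}\label{sec:bottle}

\subsection{Chains of hyperplanes}

A \emph{chain} is a sequence of hyperplanes $H_0,\dots,H_k$, where $k\ge1$, with halfspaces $H_0^+\supsetneq\dots\supsetneq H_k^+$. If a geodesic crosses $H_0,\dots,H_k$ in this order, and consecutive labels are not adjacent, then the halfspaces containing its endpoint make these hyperplanes a chain.

\begin{lemma}\label{lem:gate}
Let $H_0,\dots,H_k$ be a chain with set of labels $\Lambda$. Let $a$ be the label of $H_0$, and let $\gate$ be the gate map to its carrier.
\begin{enumerate}
\item The set $\gate(H_k^+)$ lies in a single coset of $A_{\Lambda^\perp}$.
\item Suppose that a path in $N$ of length $L$ joins a vertex $x$ of the carrier to $y\in H_k^+$. Then $d(x,\gate(y))\le L$, and $d_N(x,\pi_v(\gate(y)))\le CL$ for every $v\in\Lk(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y,y'\in H_k^+$, and let $J$ be a hyperplane separating $\gate(y)$ from $\gate(y')$. It separates $y$ from $y'$, so $J\ne H_0$, and hence $J$ crosses $H_0$. For $j\ge1$, it separates two vertices in $H_j^+$ and two vertices outside $H_j^+$, so it crosses $H_j$. Its label therefore lies in $\Lambda^\perp$, which proves (1).

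In (2), we have $L\ge1$ and $d(x,\gate(y))\le d(x,y)\le L$. Thus $|\chi(\gate(y))|\le CL$, and so $d(x,\pi_v(\gate(y)))\le CL$. These two points of $N$ lie in one coset of $A_{\St(a)}$, and Lemma~\ref{lem:push}(1) applies.
\end{proof}

\subsection{Counting functions}

Let $\Lambda\subseteq\Gamma$ be irreducible with at least two vertices. Fix a periodic sequence $(a_i)_{i\in\Z}$ in $\Lambda$, of period $m$, that visits every vertex of $\Lambda$ and in which consecutive terms are distinct and non-adjacent. A \emph{$\Lambda$-path} is a map $\gamma\colon\Z\to A$ with $\gamma(i)=\gamma(i-1)a_i^{\pm1}$ for all $i$. It is a geodesic. Let $H_i$ be the hyperplane separating $\gamma(i-1)$ from $\gamma(i)$, and let $H_i^+$ be its side containing $\gamma(i)$. These halfspaces are nested. The \emph{counting function} of $\gamma$ is
\[
u_\gamma\colon A\to\Z,\qquad u_\gamma(x)=\max\{i:x\in H_i^+\}.
\]
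It is $1$-Lipschitz, and $u_\gamma(\gamma(s)k)=s$ for $k\in A_{\Lambda^\perp}$. It varies by at most one on each coset $g\langle v\rangle$, because consecutive hyperplanes $H_i$ have different labels.

\begin{lemma}\label{lem:count}
Let $M$ be a cone of $N$, and let $\gamma_n$ be $\Lambda$-paths with $u_{\gamma_n}(o_n)=O(r_n)$. Let $u=\lim u_{\gamma_n}/r_n\colon M\to\R$. Suppose that $u$ is not locally constant at $z=\lim z_n$. Then, for every $\delta>0$ and almost all $n$, there is $q_n\in\gamma_n(\Z)A_{\Lambda^\perp}$ with
\[
d(z_n,q_n)\le\delta r_n\qquad\text{and}\qquad d_N(z_n,\pi_v(q_n))\le\delta r_n\quad\text{for all }v\in\Lambda^\perp.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$. For almost all $n$, there is a path in $N$ of length at most $\eta r_n$, with one end at $z_n$, such that the values of $u_{\gamma_n}$ at its two ends differ by more than $m$. For some $i$, a subpath therefore joins the carrier of $H_i$ to a vertex $y\in H_{i+m}^+$. The chain $H_i,\dots,H_{i+m}$ has set of labels $\Lambda$. None of $H_{i+1},\dots,H_{i+m}$ crosses the carrier of $H_i$, so the gate of $\gamma_n(i+m)$ is $\gamma_n(i)$. By Lemma~\ref{lem:gate}, the gate $q_n$ of $y$ lies in $\gamma_n(i)A_{\Lambda^\perp}$, and both distances in the statement are at most $C\eta r_n$.
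\end{proof}

\subsection{Wide and narrow words}

In this subsection, every vertex of $\Gamma$ is assumed to have degree at least two. The \emph{support} of a word is the set of vertices occurring in it. A \emph{subsequence} of a word is obtained by deleting any of its letters.

\begin{definition}
A word with support $\Lambda$ is \emph{wide} if $|\Lambda^\perp|\ge2$. A word is \emph{narrow} if it has a subsequence $a_0^{\pm1}\cdots a_k^{\pm1}$, with $k\ge1$, such that $a_0=a_k$, consecutive $a_j$ are distinct and non-adjacent, and $|\{a_0,\dots,a_k\}^\perp|\le1$.
\end{definition}

Powers of a generator are wide. A word with a narrow subsequence is narrow.

\begin{lemma}\label{lem:words}
A word that is not narrow is equal in $A$ to a product of at most $C$ wide words, each of which is a subsequence of it.
\end{lemma}

\begin{proof}
We induct on the size of the support $\Lambda$ of the word $w$. We may assume that $w$ is not wide, so that $|\Lambda|\ge2$ and $|\Lambda^\perp|\le1$. If $\Lambda$ is a join, then $w$ equals a product of two subsequences with smaller supports.

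Otherwise, the complement graph of $\Lambda$ has a closed walk $a_0,\dots,a_k$ that visits all its vertices, with $k\le2|V|$. Since $w$ is not narrow, it does not have $k+1$ disjoint subwords with support $\Lambda$. Repeatedly cut off the shortest prefix with support $\Lambda$, and split the last letter off each such prefix. This cuts $w$ into at most $2k+1$ subwords with smaller supports. In both cases the inductive hypothesis applies to the pieces.
\end{proof}

The next result provides points that every path from $x$ to $y$ must approach on average, and that differ from each other by few wide words.

\begin{proposition}[Bottlenecks]\label{prop:bottle}
For all $x,y\in N$ there are points $x=z_0,z_1,\dots,z_{k+1}=y$ of $N$ with the following properties.
\begin{enumerate}
\item Each $z_i^{-1}z_{i+1}$ is a product of at most $C$ wide words, each of length at most $C(d(x,y)+1)$.
\item Every path $\beta$ in $N$ from $x$ to $y$ satisfies $\sum_i d_N(z_i,\beta)\le C|\beta|$.
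\end{enumerate}
\end{proposition}

\begin{proof}
Write a geodesic word for $x^{-1}y$ as $w_1\cdots w_kw_{k+1}$, where $w_{k+1}$ is not narrow and, for $i\le k$, the word $w_i$ is narrow but has no narrow proper prefix. Put $g_i=xw_1\cdots w_i$.

Let $1\le i\le k$. A subsequence witnessing that $w_i$ is narrow gives a chain of hyperplanes separating $g_{i-1}$ from $g_i$, whose positive sides contain $y$. Call its first and last members $H_i$ and $J_i$. They have the same label $b_i$. If $\Lambda_i$ is the set of labels of the chain, choose $v_i\in\Lk(b_i)$ with $\Lambda_i^\perp\subseteq\{v_i\}$. Let $\gate_i$ be the gate map to the carrier of $H_i$, and set
\[
q_i=\gate_i(g_i),\qquad z_i=\pi_{v_i}(q_i).
\]
By Lemma~\ref{lem:gate}(1), the map $\pi_{v_i}\circ\gate_i$ takes the constant value $z_i$ on $J_i^+$.

The point $q_i$ lies on a geodesic from $g_{i-1}$ to $g_i$. Hence $g_{i-1}^{-1}q_i$ and $q_i^{-1}g_i$ are represented by subsequences of $w_i$. Such a subsequence is not narrow once its last letter is removed. Also, $q_i^{-1}z_i$ is a power of $v_i$ of length at most $|\chi(q_i)|\le D(d(x,y)+2)$. Now (1) follows from Lemma~\ref{lem:words}.

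For (2), let $\beta_i$ be the subpath of $\beta$ that ends with the first edge dual to $J_i$, and begins with the last earlier edge dual to $H_i$. Lemma~\ref{lem:gate}(2) gives $d_N(z_i,\beta)\le C|\beta_i|$. If $i<j$ and $b_i=b_j$, then $J_i$ and $H_j$ do not cross, so $J_i^+\supsetneq H_j^+$. In that case $\beta_i$ ends before $\beta_j$ begins. Therefore $\sum_i|\beta_i|\le|V|\,|\beta|$.
\end{proof}

\section{Recognising strips}\label{sec:strips}

The goal of this section is the following statement.

\begin{theorem}\label{thm:strips}
Let $\Gamma$ and $\Gamma'$ be stiff. For all $K$ and $\varepsilon>0$ there is $r_0$ with the following property. Let $f\colon N\to N'$ be a $K$-quasi-isometry, let $x$ be a point of a strip $\ell$, and let $r\ge r_0$. Then there is a strip $\ell'\subseteq N'$ such that $d_{N'}(f(y),\ell')\le\varepsilon r$ for all $y\in\ell$ with $d_N(x,y)\le r$.
\end{theorem}

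\subsection{Planes in the asymptotic cone}

We first identify limit strips by a property that is invariant under quasi-isometries.

\begin{proposition}\label{prop:plane}
Let $\Gamma$ be stiff and let $M$ be a cone of $N$. Let $F\colon\R^2\to M$ be a limit of uniform quasi-isometric embeddings $\Z^2\to N$, with image $E$. Suppose that a Lipschitz function $u\colon M\to\R$ is locally constant on $M\setminus E$ and satisfies $u(F(s,t))=s$. Then the set
\[
S=\{s\in\R:F(\{s\}\times\R)\text{ is a limit strip}\}
\]
is dense in $\R$.
\end{proposition}

We keep this notation until the end of the subsection. Bounded subsets of $E$ are relatively compact, and $u$ is constant on every path that avoids $E$. This has the following consequence.
\begin{itemize}
\item[$(*)$] Given infinitely many paths in a bounded subset of $M$, whose pairwise distances have a positive lower bound, $u$ is constant on one of them.
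\end{itemize}

\begin{lemma}\label{lem:constant}
The function $u$ is constant on every limit strip.
\end{lemma}

\begin{proof}
A compact segment of a limit strip has the form $\sigma(t)=\lim\pi_b(g_na^{\lfloor tr_n\rfloor})$, where $e=\{a,b\}$ is an edge and $t$ ranges over a compact interval. By \ref{S3}, there are distinct non-adjacent vertices $c,c'\in\Lk(e)$. Fix $\delta>0$. For $j\ge1$, put
\[
k_{j,n}=c^j(c')^{\lfloor\delta r_n\rfloor},\qquad\sigma_j(t)=\lim\pi_b(g_nk_{j,n}a^{\lfloor tr_n\rfloor}).
\]
By Lemma~\ref{lem:push}(1), each $\sigma_j$ is a path that stays pointwise within $C\delta$ of $\sigma$. The retraction of $A$ onto the free group $\langle c,c'\rangle$ shows that the cosets $k_{j,n}A_e$, for distinct $j$, are at least $2\lfloor\delta r_n\rfloor$ apart. So the paths $\sigma_j$ are pairwise at least $2\delta$ apart. By $(*)$, the function $u$ is constant on one of them. Now let $\delta\to0$.
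\end{proof}

Call a sequence $(g_n)$ in $A$ \emph{admissible} if $\chi(g_n)=O(r_n)$ and $(\pi_v(g_n))$ defines a point of $M$. By Lemma~\ref{lem:push}(2), this does not depend on $v$. For adjacent $v$ and $w$, the points $\pi_v(g_n)$ and $\pi_w(g_n)$ lie in one strip. Since $\Gamma$ is connected, Lemma~\ref{lem:constant} shows that
\[
u[g_n]\coloneqq u(\lim\pi_v(g_n))
\]
does not depend on $v$ either. In particular, multiplying $g_n$ on the right by a power of a generator, with exponent $O(r_n)$, preserves both admissibility and the value $u[g_n]$.

\begin{lemma}\label{lem:wide}
Let $(g_n)$ be admissible, and let $\lambda_n$ be wide words of length $O(r_n)$. Then $(g_n\lambda_n)$ is admissible, and $S$ contains every number strictly between $u[g_n]$ and $u[g_n\lambda_n]$.
\end{lemma}

\begin{proof}
We may assume that all the $\lambda_n$ have the same support $\Lambda$. Choose distinct $v,w\in\Lambda^\perp$. Admissibility follows from Lemma~\ref{lem:push}(1). For $\tau\in[0,1]$, let $\lambda_n(\tau)$ be the prefix of $\lambda_n$ of length $\lfloor\tau|\lambda_n|\rfloor$.

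Suppose first that $v$ and $w$ are not adjacent. For $j\ge1$, put
\[
k_{j,n}=v^jw^{\lfloor r_n\rfloor},\qquad\rho_j(\tau)=\lim\pi_v(g_nk_{j,n}\lambda_n(\tau)).
\]
We have $\pi_v(g_n)=\pi_v(g_nv^j)$ and $\pi_w(g_nv^j)=\pi_w(g_nk_{j,n})$. So, by Lemma~\ref{lem:push}, the $\rho_j$ are paths in a bounded set that does not depend on $j$. Retracting onto the free group $\langle v,w\rangle$ shows that the cosets $k_{j,n}A_{\Lambda\cup\{v\}}$ are pairwise at least $2\lfloor r_n\rfloor$ apart. By $(*)$, the function $u$ is constant on some $\rho_j$. Since $k_{j,n}$ commutes with $\lambda_n$, we get
\[
u[g_n]=u[g_nk_{j,n}]=u[g_n\lambda_nk_{j,n}]=u[g_n\lambda_n],
\]
and there is nothing more to prove.

Suppose now that $v$ and $w$ are adjacent. By Lemma~\ref{lem:push}(1), the formula
\[
\rho(\tau,t)=\lim\pi_v(g_n\lambda_n(\tau)w^{\lfloor tr_n\rfloor})
\]
defines a continuous map $[0,1]\times\R\to M$. Each $\rho(\tau,\cdot)$ parametrises a limit strip, so $u(\rho(\tau,t))=\bar u(\tau)$ depends only on $\tau$. Let $s$ lie strictly between $\bar u(0)=u[g_n]$ and $\bar u(1)=u[g_n\lambda_n]$, and let $\tau>0$ be the first time at which $\bar u(\tau)=s$. Then $u$ is not locally constant at any of the points $\rho(\tau,t)$. Hence this limit strip lies in $E\cap u^{-1}(s)=F(\{s\}\times\R)$. A bi-Lipschitz embedding of $\R$ in $\R$ is onto, so the two lines coincide and $s\in S$.
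\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Let $s_1<s_2$, and put $p=F(s_1,0)=\lim x_n$ and $q=F(s_2,0)=\lim y_n$. Choose two polygonal arcs in $\R^2$ from $(s_1,0)$ to $(s_2,0)$ that meet only at their ends. Their images in $M$ are limits of paths $\beta_n$ and $\beta_n'$ in $N$ from $x_n$ to $y_n$, of length at most $Lr_n$ for some $L$. Let $\varepsilon>0$ be less than half the distance from $p$ to $q$. By compactness, there is $\delta>0$ such that every point of $M$ within $\delta$ of both image arcs is at distance less than $\varepsilon$ from $p$ or from $q$.

Apply Proposition~\ref{prop:bottle} to $x_n$ and $y_n$. By part (2), all but at most $2CL/\delta$ of the points $z_i$ are within $\delta r_n$ of both $\beta_n$ and $\beta_n'$. For almost all $n$, every such point is within $\varepsilon r_n$ of $x_n$ or of $y_n$, since a sequence of exceptions would have a limit contradicting the choice of $\delta$.

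Let $j$ be the first index for which $z_j$ is within $\varepsilon r_n$ of $y_n$. Let $i<j$ be the last earlier index for which $z_i$ is within $\varepsilon r_n$ of $x_n$. Then $j-i\le2CL/\delta+1$. Write $x_n'=z_i$ and $y_n'=z_j$. By part (1), we obtain $y_n'$ from $x_n'$ by multiplying by a number of wide words that is bounded independently of $n$, each of length $O(r_n)$.

Repeated use of Lemma~\ref{lem:wide} shows that $S$ contains all but finitely many of the numbers between $u(\lim x_n')$ and $u(\lim y_n')$. These two values tend to $s_1$ and $s_2$ as $\varepsilon\to0$. So $S$ meets $(s_1,s_2)$.
\end{proof}

\subsection{Returning to finite scales}

\begin{proof}[Proof of Theorem~\ref{thm:strips}]
Suppose that the statement fails for some $K$ and $\varepsilon$, and take counterexamples $f_n,\ell_n,x_n,r_n$ with $r_n\to\infty$. We may assume that $\ell_n=N\cap x_nA_e$ for a fixed edge $e=\{a,b\}$. Let $M$ and $M'$ be the cones of $N$ and $N'$ with scales $r_n$ and base points $x_n$ and $f_n(x_n)$. Let $f_\infty\colon M\to M'$ be the limit of the $f_n$.

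Put $\Lambda=\Lk(e)$. By \ref{S3}, there are $\Lambda$-paths $\gamma_n$ with $\gamma_n(0)=x_n$, and $\Lambda^\perp=e$. The maps
\[
P_n\colon\Z^2\to N,\qquad P_n(s,t)=\pi_b(\gamma_n(s)a^t),
\]
take values in a coset of $A_\Lambda\times A_e\le A_{\St(b)}$. They are uniform quasi-isometric embeddings for $d$, and hence for $d_N$ by Lemma~\ref{lem:push}(1). Let $P\colon\R^2\to M$ be their limit, and let $u=\lim u_{\gamma_n}/r_n$. Then $u(P(s,t))=s$ and $P(\{0\}\times\R)=\lim\ell_n$. By Lemma~\ref{lem:count}, the function $u$ is locally constant outside the closed set $P(\R^2)$.

Proposition~\ref{prop:plane} now applies in $M'$ to $f_\infty\circ P$ and $u\circ f_\infty^{-1}$. Taking $s\in S$ close to $0$, we find a limit strip $\lim\ell_n'$ whose $\varepsilon/2$-neighbourhood contains $f_\infty(\lim\ell_n)$. By assumption, there are $y_n\in\ell_n$ with $d_N(x_n,y_n)\le r_n$ and $d_{N'}(f_n(y_n),\ell_n')>\varepsilon r_n$. The point $\lim y_n$ gives a contradiction.
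\end{proof}

\section{Extending quasi-isometries}\label{sec:extend}

In this section, $\Gamma$ and $\Gamma'$ are stiff, and $f\colon N\to N'$ is a $K$-quasi-isometry.

\subsection{From strips to the extension graph}

\begin{lemma}\label{lem:edges}
There is a bijection $\alpha_f$ from the edges of $\ext\Gamma$ to the edges of $\ext{\Gamma'}$ with the following properties.
\begin{enumerate}
\item If $x,y$ lie in a strip of class $\mathbf e$, with $r=d_N(x,y)$, and $\alpha_f(\mathbf e)=\{\mathbf a,\mathbf b\}$, then uniformly as $r\to\infty$,
\begin{equation}\label{eq:alpha}
\theta'(f(y))-\theta'(f(x))=t([\mathbf a]-[\mathbf b])+o(r),\qquad\text{where }|t|\asymp r.
\end{equation}
\item If $x$ lies in a strip of class $\mathbf e$, then $f(x)$ is within $C$ of a strip of class $\alpha_f(\mathbf e)$.
\item The map $\alpha_f$ is unchanged by bounded perturbations of $f$, and $\alpha_{f'\circ f}=\alpha_{f'}\circ\alpha_f$.
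\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,y$ lie in a strip $\ell$. By Theorem~\ref{thm:strips}, the points $f(x)$ and $f(y)$ are within $o(r)$ of a single strip $\ell'$. By \eqref{eq:theta}, formula \eqref{eq:alpha} holds with $\{\mathbf a,\mathbf b\}$ the class of $\ell'$. Once $r$ exceeds a uniform threshold, this class is determined by $(x,y)$. Indeed, it marks the two coordinates of the left-hand side that are largest in absolute value, and these exceed all the others by a definite multiple of $r$.

Since $\theta'\circ f$ is coarsely Lipschitz, the class does not change when $x$ or $y$ moves by a distance that is small compared with $r$. Moving $x$ and $y$ apart along $\ell$ in bounded steps, we see that it depends only on $\ell$. Strips of the same class are at finite Hausdorff distance, so by taking $r$ large we see that it depends only on the class $\mathbf e$ of $\ell$. This defines $\alpha_f(\mathbf e)$ and proves (1). Taking $r$ just above the threshold proves (2).

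Formula \eqref{eq:alpha} characterises $\alpha_f$, so bounded perturbations have no effect. For the composition rule, replace $f(x)$ and $f(y)$ by nearest points of $\ell'$, at a cost of $o(r)$, and apply \eqref{eq:alpha} to $f'$. Finally, taking $f'$ to be a quasi-inverse of $f$ shows that $\alpha_f$ is a bijection.
\end{proof}

We use Whitney's theorem \cite{Whitney} in the following form. Consider a finite $3$-connected simplicial graph, a second graph without isolated vertices, and a bijection between their edge sets under which the cycles of one correspond exactly to the cycles of the other. Then the bijection is induced by a graph isomorphism.

\begin{proposition}\label{prop:iso}
The bijection $\alpha_f$ is induced by a unique isomorphism $\ext\Gamma\to\ext{\Gamma'}$.
\end{proposition}

\begin{proof}
A triangle of $\ext\Gamma$ has the form $g\{a,b,c\}$. For large $r$, the points $\pi_a(ga^r)$, $\pi_b(ga^r)$ and $\pi_c(ga^r)$ are at pairwise distances comparable to $r$. The three pairs lie in strips whose classes are the three edges of the triangle. Summing \eqref{eq:alpha} around these points gives
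\[
\sum_{i=1}^3t_i([\mathbf a_i]-[\mathbf b_i])=o(r),\qquad|t_i|\asymp r,
\]
where the $\{\mathbf a_i,\mathbf b_i\}$ are the three distinct image edges. No vertex can then belong to exactly one of these edges, so they form a triangle. The same holds for $\alpha_f^{-1}$. By Lemma~\ref{lem:cycles}, the cycles are exactly the minimal nonempty edge sets that are sums of triangles modulo $2$. Thus $\alpha_f$ and its inverse preserve cycles.

By Lemma~\ref{lem:graph} and Whitney's theorem, the restriction of $\alpha_f$ to the edges of $g\Gamma$ is induced by an injective map $\alpha_g$ on its vertices. Each vertex of $g\St(w)$ lies on at least two edges of that star, because every edge of $\Gamma$ lies in a triangle. Its image is the common endpoint of the images of those edges. So $\alpha_g$ and $\alpha_{gw}$ agree on $g\St(w)$. By \eqref{eq:copies}, the maps $\alpha_g$ fit together to give a vertex map that induces $\alpha_f$. The same description of the image of a vertex shows that this map is unique. The construction applied to $\alpha_f^{-1}$ gives its inverse.
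\end{proof}

\subsection{From the extension graph to the ambient group}

Let $\alpha\colon\ext\Gamma\to\ext{\Gamma'}$ be any isomorphism. By Lemma~\ref{lem:graph}, Theorem~\ref{thm:huang} provides a bijection $\Phi$ with $\alpha(g\Gamma)=\Phi(g)\Gamma'$. Fix $g\in A$, and define an isomorphism $v\mapsto v'$ from $\Gamma$ to $\Gamma'$ by $\alpha(gvg^{-1})=\Phi(g)v'\Phi(g)^{-1}$.

\begin{lemma}\label{lem:flats}
There are bijections $\phi_v\colon\Z\to\Z$, depending on $g$ and fixing $0$, such that for all adjacent $v,w$ and all $i,j\in\Z$,
\[
\Phi(gv^iw^j)=\Phi(g)(v')^{\phi_v(i)}(w')^{\phi_w(j)}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:graph} gives $\bigcap_{s\in\St(v)}\St(s)=\{v\}$. By \eqref{eq:copies}, it follows that
\[
g\langle v\rangle=\{k\in A:g\St(v)\subseteq k\Gamma\}.
\]
Hence $\Phi(g\langle v\rangle)=\Phi(g)\langle v'\rangle$, which defines $\phi_v$. The elements $gv^i$ and $g$ conjugate $w$ to the same vertex of $\ext\Gamma$, so the same argument gives $\Phi(gv^iw^j)\in\Phi(gv^i)\langle w'\rangle$. Symmetrically, $\Phi(gv^iw^j)\in\Phi(gw^j)\langle v'\rangle$. These two cosets meet only in the stated point.
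\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $f$ as a map $N\to N'$. Let $\alpha$ be the isomorphism from Proposition~\ref{prop:iso}, and let $\Phi$ be the corresponding bijection.

\emph{The map $\Phi$ is close to $f$.} Let $x\in N$, and let $e'$ be an edge of $\Gamma'$. The edge $\Phi(x)e'$ is the image of an edge of $x\Gamma$, which is the class of a strip through $x$. By Lemma~\ref{lem:edges}(2), the point $f(x)$ is within $C$ of a strip of class $\Phi(x)e'$. Any such strip lies in $\Phi(x)A_{e'\cup\Lk(e')}$. So at most $C$ of the hyperplanes separating $f(x)$ from $\Phi(x)$ have a label outside $e'\cup\Lk(e')$. By Lemma~\ref{lem:graph}, the graph $\Gamma'$ is not a cone, so each of its vertices lies outside $e'\cup\Lk(e')$ for some $e'$. Therefore $d(f(x),\Phi(x))\le C$.

\emph{The map $\Phi$ is bi-Lipschitz.} Let $g\in A$ and $v\in V$, and choose $w\in\Lk(v)$. The points $\pi_w(g)$ and $\pi_w(gv)$ are at distance at most $C$ in $N$. By the previous step, their images under $\Phi$ are at distance at most $C$. By Lemma~\ref{lem:flats}, this distance is at least $|\phi_v(1)|=d(\Phi(g),\Phi(gv))$. So $\Phi$ is $C$-Lipschitz. The same argument for a quasi-inverse of $f$ shows that $\Phi^{-1}$ is $C$-Lipschitz.

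\emph{The map $\Phi$ respects heights.} Each $\phi_v$ is now a $C$-bi-Lipschitz bijection of $\Z$ that fixes $0$. Such a map is coarsely monotone: after a change of sign, $\phi_v(j)<\phi_v(j')$ whenever $j'-j$ exceeds a uniform constant. The integers sent between $0$ and $\phi_v(i)$ are therefore those between $0$ and $i$, with boundedly many exceptions. Counting them gives $\phi_v(i)=\pm i+O(1)$, with a sign independent of $i$.

Put $\lambda=\pm\chi'(v')/\chi(v)$, with this sign. Then $\chi'\circ\Phi-\lambda\chi$ varies by at most $C$ on $g\langle v\rangle$. It is bounded by $C$ at the point $\pi_v(g)\in N$, where $\Phi$ is close to $f$. Hence
\begin{equation}\label{eq:height}
|\chi'\circ\Phi-\lambda\chi|\le C\quad\text{on }g\langle v\rangle.
\end{equation}
By Lemma~\ref{lem:flats}, the cosets $g\langle v\rangle$ and $gw\langle v\rangle$ give the same $\lambda$ when $w\in\Lk(v)$. So $\lambda$ depends only on the vertex $gvg^{-1}$ of $\ext\Gamma$. For adjacent $v$ and $w$, apply \eqref{eq:height} to $g\langle v\rangle$ and $gv^r\langle w\rangle$ at their common point $gv^r$, and let $r\to\infty$. This shows that $gvg^{-1}$ and $gwg^{-1}$ give the same $\lambda$. As $\ext\Gamma$ is connected, $\lambda$ is constant, and \eqref{eq:height} holds on all of $A$.

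Finally, the isomorphism $v\mapsto v'$ satisfies $\chi'(v')=|\lambda|\chi(v)$ for all $v$. Both characters are onto $\Z$, so $|\lambda|=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
Suppose that a quasi-isometry of $A$ preserves $\chi$ up to sign and bounded error. It restricts, up to bounded error, to a coarse equivalence of the kernel with itself. This is a quasi-isometry, because the kernel is finitely generated. So restriction is a homomorphism, and it is onto by Theorem~\ref{thm:main}.

Suppose that $[\Phi]$ restricts to the identity. By Theorem~\ref{thm:huang}, we may assume that $\Phi$ comes from an automorphism $\alpha$ of $\ext\Gamma$. By Lemma~\ref{lem:flats}, a strip of class $\mathbf e$ then lies in a bounded neighbourhood of a strip of class $\alpha(\mathbf e)$. Formula \eqref{eq:theta} gives $\alpha(\mathbf e)=\mathbf e$. Thus $\alpha$ and $\Phi$ are identity maps.
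\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
A quasi-isometry $G\to N$ gives a quasi-action of $G$ on $N$ by uniform quasi-isometries $f_g$. By Lemma~\ref{lem:edges}(3), and the uniqueness in Proposition~\ref{prop:iso} and Theorem~\ref{thm:huang}, their extensions $\Phi_g$ form an action of $G$ on $A$ by uniformly bi-Lipschitz maps. The orbit map $g\mapsto\Phi_g(1)$ is at bounded distance from the original map $G\to N$.

Huang and Kleiner \cite[Theorem~1.5]{HK} proved that, if $A$ is non-cyclic and $\Out(A)$ is finite, then any quasi-action of any group on $A$ is quasiconjugate to a cubical action on a $\mathrm{CAT}(0)$ cube complex $Y$. The description of the orbit map shows that this action is proper and has orbits as claimed.
\end{proof}

\section{Stallings--Bieri groups}\label{sec:SB}

A tree is \emph{bushy} if every point is uniformly close to the centre of an ideal triangle. We use two known results.
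\begin{itemize}
\item A quasi-isometric embedding between two products of $n$ bushy trees is, up to permuting the factors, at bounded distance from a product of quasi-isometric embeddings. The constants depend only on the trees and the original constants (Bowditch \cite{Bowditch}).
\item A cobounded quasi-action on a bushy tree of bounded valence is quasiconjugate to an action by automorphisms on such a tree (Mosher, Sageev and Whyte \cite[Theorem~1]{MSW}).
\end{itemize}

\subsection{Splitting quasi-isometries}

\begin{proof}[Proof of Theorem~\ref{thm:SB}(1)]
Every element of $F_2^n$ is the product of its $n$ coordinates, each of which is supported in a star. By Lemma~\ref{lem:push}, the subgroup $\SB_n$ is undistorted. So a quasi-isometry $f$ of $\SB_n$ extends to a quasi-isometric embedding into $T^n$ of the $2n$-neighbourhood of $\SB_n$.

Let $Y\subseteq T$ be the component of $1$ in the subgraph spanned by the vertices of heights $0$, $1$ and $2$. These have degrees $2$, $4$ and $2$ in $Y$, so $Y$ is bushy. For $x\in\SB_n$, the product $x_1Y\times\dots\times x_nY$ lies in the above neighbourhood. On it, $f$ is uniformly close to a product of embeddings $f_{x,i}\colon x_iY\to T$, where $f_{x,i}$ takes values in the factor numbered $\sigma_x(i)$, for some permutation $\sigma_x$.

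Suppose that $x,y\in\SB_n$ satisfy $x_i=y_i$. The copies of $x_iY$ through $x$ and $y$ are parallel, so $\sigma_x(i)=\sigma_y(i)$, and $f_{x,i}$ and $f_{y,i}$ are at finite distance. They therefore induce the same boundary map. Since $Y$ is bushy, the Morse lemma shows that they are at uniformly bounded distance.

Any values of two coordinates are attained by some point of $\SB_n$, because $n\ge3$. Since $\sigma_x(i)$ depends only on $x_i$, the $n$ nonempty sets $\{\sigma_x(i):x\in\SB_n\}$ are pairwise disjoint. So $\sigma_x$ does not depend on $x$, and we may assume that it is the identity. We have shown that there are maps $f_i\colon F_2\to T$ such that $f(x)$ is uniformly close to $(f_1(x_1),\dots,f_n(x_n))$. Each edge of a factor lifts to a bounded step in $\SB_n$, so the $f_i$ are coarsely Lipschitz. The same argument for a quasi-inverse of $f$ shows that they are quasi-isometries.

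Put $c_i=h(f_i(1))$ and $\psi_i=h\circ f_i-c_i$. Then $\sum_i\psi_i(x_i)=O(1)$ for $x\in\SB_n$. Let $a$ be a generator of $F_2$, and set $\psi(t)=-\psi_n(a^{-t})$. Points with at most two nontrivial coordinates give $\psi_i=\psi\circ h+O(1)$ for $i<n$. The points with $x_1=a^s$, $x_2=a^t$, $x_n=a^{-s-t}$ and all other coordinates trivial give $\psi(s+t)=\psi(s)+\psi(t)+O(1)$. Hence $\psi(t)=\lambda t+O(1)$ for some $\lambda$ with $|\lambda|\le C$. Also, $\psi_n(x)=-\psi_1(a^{-h(x)})+O(1)=\lambda h(x)+O(1)$. The number $\lambda$ is multiplicative under composition, so it is nonzero.
\end{proof}

\subsection{Straightening the height}

Part (1) only gives a height that is preserved up to bounded error. The next lemma makes it exact. It is in the spirit of results on quasimorphisms and approximate subgroups; compare \cite{Hrushovski}.

\begin{lemma}\label{lem:qm}
Let $\mathcal G$ be a second countable locally compact group, $L$ a discrete subgroup, and $c\colon\mathcal G\to\R$ an unbounded continuous quasimorphism. Suppose that $c$ is bounded on $L$, and that each set $\{|c|\le R\}$ lies in $LQ_R$ for some compact set $Q_R$. Then $c$ is at bounded distance from a homomorphism.
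\end{lemma}

\begin{proof}
We first find a nonzero homomorphism $\tau\colon\mathcal G\to\R$ that is bounded on each set $\{|c|\le R\}$. Left Haar measure descends to a measure $\mu$ on $L\backslash\mathcal G$. It satisfies $\mu(Ug)=m(g)\mu(U)$ for a homomorphism $m\colon\mathcal G\to\R_{>0}$. The Borel function $\bar c(Lg)=\sup_{l\in L}c(lg)$ satisfies $\bar c(yg)=\bar c(y)+c(g)+O(1)$. The sets $U_R=\{|\bar c|\le R\}$ have finite measure, and we fix $R_0$ with $\mu(U_{R_0})>0$.

If $|c(g)|\le R$, then $U_{R_0}g$ and $U_{R_0}g^{-1}$ lie in $U_{R'}$, where $R'$ does not depend on $g$. So if $m$ is nontrivial, we can take $\tau=\log m$. Otherwise $\mu$ is invariant. In that case, put $W=\{\bar c\ge-R_0\}$ and
\[
\tau(g)=\int(\mathbf 1_W-\mathbf 1_{Wg})\,d\mu.
\]
For $|c(g)|\le R$, the integrand is supported in a set $U_{R'}$ that does not depend on $g$. Invariance of $\mu$ makes $\tau$ a homomorphism. If $c(g)$ is large, then $Wg\subseteq W\setminus U_{R_0}$, so $\tau(g)>0$.

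Now let $\hat c$ be the homogenisation of $c$, and fix $g_0$ with $\hat c(g_0)>0$. For $g\in\mathcal G$, put $k=\lfloor\hat c(g)/\hat c(g_0)\rfloor$. Then $c(g_0^{-k}g)$ is uniformly bounded, so $\tau(g)=k\tau(g_0)+O(1)$. Thus $\tau$ is at bounded distance from a multiple of $c$, and this multiple is nonzero because $\tau\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SB}(2)]
The group $G$ quasi-acts properly and coboundedly on $\SB_n$. The numbers $\lambda$ from part (1) define a homomorphism $G\to\R^\times$ with bounded image, so they are all $\pm1$. After passing to a finite index subgroup, we may assume that $\lambda=1$ and that the factors are not permuted. Then $G$ quasi-acts coboundedly on each factor. Quasiconjugate these quasi-actions to actions on bounded valence trees $T_i$. Let $G_i$ be the closure of the image of $G$ in $\Aut(T_i)$, and put $\mathcal G=\prod_iG_i$. The action of $G$ on $\prod_iT_i$ is proper, so $G$ maps with finite kernel onto a discrete subgroup $L\le\mathcal G$.

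Transport $h$ to a function $h_i$ on the vertices of $T_i$. By part (1), the quantity
\[
h_i(gx)-h_i(gy)-h_i(x)+h_i(y)
\]
is uniformly bounded for $g\in G$, and hence for $g\in G_i$. Fix a vertex $o=(o_i)$ of $\prod_iT_i$. Then $c(g)=\sum_i(h_i(g_io_i)-h_i(o_i))$ is a locally constant quasimorphism on $\mathcal G$. It is unbounded on each $G_i$ and bounded on $L$. Each set $\{x:|\sum_ih_i(x_i)|\le R\}$ lies in a bounded neighbourhood of $Lo$, so Lemma~\ref{lem:qm} applies.

Let $\tau$ be the resulting homomorphism. It is nonzero on each $G_i$. It is bounded, and therefore zero, on $L$ and on the open stabiliser of $o$. In particular, it is locally constant. The set $\{|\tau|\le1\}$ lies in $LQ$ for a compact set $Q$, on which $\tau$ takes finitely many values. So the image of $\tau$ is infinite cyclic, and $L$ is cocompact in $\ker\tau$. Rescaling $\tau$ completes the proof.
\end{proof}

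\section{Asymptotic cones}\label{sec:cones}

We use the following part of the main theorem of \cite{CGMM}. If $\BB_\Gamma$ is finitely presented and its Dehn function is not at most quadratic, then $\Gamma$ has a subgraph $\Lambda_1*\Lambda_2$, maximal among joins, such that $\Lambda_1$ and $\Lambda_2$ are irreducible and have at least two vertices each. By maximality, $\Lambda_1^\perp=\Lambda_2$ and $\Lambda_2^\perp=\Lambda_1$.

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
If the Dehn function is at most quadratic, then all cones are simply connected by Papasoglu's theorem \cite{Papasoglu}, as noted in \cite{CGMM}. Suppose that it is not, and take $\Lambda_1$ and $\Lambda_2$ as above. Let $\chi$ send every vertex to $1$, and let $M$ be any cone of $N$. By homogeneity, we may take all its base points to be $1$. We show that $M$ is not simply connected.

Choose $a\in\Lambda_1$ and $b\in\Lambda_2$, and put $p_n=a^{\lfloor r_n\rfloor}$. For $i=1,2$, let $\gamma_i$ be a $\Lambda_i$-path with $\gamma_i(0)=1$ whose exponents alternate in sign, so that $|\chi\circ\gamma_i|\le1$. The counting functions of the paths $p_n\gamma_i$ have absolute value at most one at the base point, which lies in $p_n\langle a\rangle$. So they define limit functions $u_i\colon M\to\R$.

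We claim that, at each point $z=\lim z_n$, at least one of $u_1$ and $u_2$ is locally constant. Otherwise, for any $\delta>0$ and almost all $n$, Lemma~\ref{lem:count} gives points
\[
p_n\gamma_1(s)k_2\quad\text{and}\quad p_nk_1\gamma_2(t),\qquad k_i\in A_{\Lambda_i},
\]
both within $\delta r_n$ of $z_n$ in the metric $d$. Comparing their coordinates in $A_{\Lambda_1}\times A_{\Lambda_2}$ gives $d(k_2,\gamma_2(t))\le2\delta r_n$. Hence $\chi(z_n)\ge\lfloor r_n\rfloor-2-3\delta r_n$. For $\delta<1/3$ this contradicts $z_n\in N$, and the claim follows. Consequently, $(u_1,u_2)$ maps each compact subset of $M$ into a finite union of horizontal and vertical lines.

Now consider the points $g_n(s,t)=p_n\gamma_1(s)\gamma_2(t)$, where $(s,t)$ runs around the boundary of the square $[0,\lfloor r_n\rfloor]^2$. The two counting functions take the values $s$ and $t$ there. Push the horizontal sides into $N$ by $\pi_b$, and the vertical sides by $\pi_a$. At each corner $g$, join $\pi_a(g)$ to $\pi_b(g)$ inside the strip $N\cap gA_{\{a,b\}}$. By Lemma~\ref{lem:push}, this gives loops in $N$ of length $O(r_n)$ through $\pi_a(p_n)=1$.

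The counting functions vary by at most two on each coset of $A_{\{a,b\}}$. So $(u_1,u_2)$ maps the limit loop once around the boundary of $[0,1]^2$. If this loop bounded a disc in $M$, the image of the disc would contain the whole square. This is impossible, since that image lies in finitely many lines.
\end{proof}

\begin{thebibliography}{ABDDY13}

\bibitem[ABDDY13]{ABDDY} A.~Abrams, N.~Brady, P.~Dani, M.~Duchin and R.~Young, \emph{Pushing fillings in right-angled Artin groups}, J. Lond. Math. Soc. 87 (2013).

\bibitem[BC12]{BC} J.~Behrstock and R.~Charney, \emph{Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann. 352 (2012).

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BKS08]{BKS} M.~Bestvina, B.~Kleiner and M.~Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).

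\bibitem[Bow16]{Bowditch} B.~H.~Bowditch, \emph{Quasi-isometric maps between direct products of hyperbolic spaces}, Internat. J. Algebra Comput. 26 (2016).

\bibitem[CGMM26]{CGMM} Y.-C.~Chang, J.~Garc\'ia-Mej\'ia and M.~Migliorini, \emph{Complete classification of the Dehn functions of Bestvina--Brady groups}, Geom. Funct. Anal. 36 (2026); arXiv:2507.07566.

\bibitem[CR26]{CR} Y.-C.~Chang and L.~Ruffoni, \emph{Matroids and isomorphism problems for Bestvina--Brady groups}, arXiv:2609.16345.

\bibitem[Dis08]{Dison} W.~Dison, \emph{An isoperimetric function for Bestvina--Brady groups}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem[HS26]{HS} M.~Hagen and A.~Sisto, \emph{Coarse embeddings of products of trees as quasi-isometry invariants}, arXiv:2607.08356.

\bibitem[Hru20]{Hrushovski} E.~Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem[Hua17]{Huang} J.~Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).

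\bibitem[HK18]{HK} J.~Huang and B.~Kleiner, \emph{Groups quasi-isometric to right-angled Artin groups}, Duke Math. J. 167 (2018); numbering as in arXiv:1601.00946.

\bibitem[Kah09]{Kahle09} M.~Kahle, \emph{Topology of random clique complexes}, Discrete Math. 309 (2009).

\bibitem[Kah14]{Kahle14} M.~Kahle, \emph{Sharp vanishing thresholds for cohomology of random flag complexes}, Ann. of Math. 179 (2014).

\bibitem[KKL98]{KKL} M.~Kapovich, B.~Kleiner and B.~Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).

\bibitem[KK13]{KK} S.-h.~Kim and T.~Koberda, \emph{Embedability between right-angled Artin groups}, Geom. Topol. 17 (2013).

\bibitem[Lau95]{Laurence} M.~Laurence, \emph{A generating set for the automorphism group of a graph group}, J. Lond. Math. Soc. 52 (1995).

\bibitem[MMV98]{MMV} J.~Meier, H.~Meinert and L.~VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998).

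\bibitem[MSW03]{MSW} L.~Mosher, M.~Sageev and K.~Whyte, \emph{Quasi-actions on trees I: bounded valence}, Ann. of Math. 158 (2003).

\bibitem[Pap96]{Papasoglu} P.~Papasoglu, \emph{On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality}, J. Differential Geom. 44 (1996).

\bibitem[Ser89]{Servatius} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).

\bibitem[Tra17]{Tran} H.~C.~Tran, \emph{Geometric embedding properties of Bestvina--Brady subgroups}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Whi33]{Whitney} H.~Whitney, \emph{2-isomorphic graphs}, Amer. J. Math. 55 (1933).

\end{thebibliography}

\end{document}
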